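\documentclass[10pt]{amsart}
\usepackage[marginratio=1:1,height=600pt,width=420pt]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lem}[propo]{Lemma}
\newtheorem{cor}[propo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cyl}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

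\title[The trichotomy for rational maps]{The trichotomy of irrationally indifferent attractors for all rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F50 (Primary), 37F10, 37F25 (Secondary)}

\begin{abstract}
We prove that every irrationally indifferent fixed point of a rational map of degree at least two has an associated critical orbit whose closure is a Jordan curve, a one-sided hairy Jordan curve, or a Cantor bouquet. The three cases correspond to Herman, Brjuno but non-Herman, and non-Brjuno rotation numbers. This is the trichotomy conjecture of Cheraghi. We make no assumption on the rotation number or on the other critical orbits. We also classify the closed invariant subsets of this orbit closure.
\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a rational map of the Riemann sphere $\hat\C$ of degree $d\geq 2$, with an \textbf{irrationally indifferent fixed point} at $0$. Thus $f(0)=0$ and $f'(0)=e^{2\pi i\alpha}$ with $\alpha\in\R\setminus\mathbb{Q}$. By the work of Fatou and Ma\~n\'e \cite{Man93}, some critical orbit accumulates on $0$ or on the boundary of the Siegel disk at $0$. The shape of such an orbit has been understood only for special maps or special rotation numbers.

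In \cite{Che23}, Cheraghi constructed an explicit model for the renormalisation of these fixed points. He showed that the attractor of the model has one of three topological types, depending on the arithmetic of $\alpha$, and conjectured the same trichotomy for all rational maps. We prove that conjecture.

\begin{main}[Trichotomy]\label{T:A}
For every $f$ as above there is a critical point $\cp$ in the Julia set such that the closure $\Lambda$ of its orbit satisfies the following:
\begin{itemize}
\item[(i)] if $\alpha$ is a Herman number, $\Lambda$ is a Jordan curve;
\item[(ii)] if $\alpha$ is a Brjuno number but not a Herman number, $\Lambda$ is a one-sided hairy Jordan curve;
\item[(iii)] if $\alpha$ is not a Brjuno number, $\Lambda$ is a Cantor bouquet.
\end{itemize}
In cases (i) and (ii), the component of $\hat\C\setminus\Lambda$ containing $0$ is the Siegel disk at $0$. In case (iii), $0\in\Lambda$.
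\end{main}

The arithmetic classes are recalled in Section~\ref{S:arith}, and the topological objects in Section~\ref{S:top}.

The dynamics on $\Lambda$ also behaves as in the model. Let $q_n$ be the denominators of the convergents of $\alpha$, and let $\omega(z)$ be the set of accumulation points of the orbit of $z$.

\begin{main}[Topological dynamics]\label{T:B}
The map $f:\Lambda\to\Lambda$ is a homeomorphism, and $f^{q_n}$ converges uniformly to the identity on $\Lambda$. There is an arc $I\subset\Lambda$ with one end at $\cp$, which reduces to a point exactly in case (i), such that
\begin{itemize}
\item[(a)] $z\mapsto\omega(z)$ is a homeomorphism from $I$ onto the space of non-empty closed invariant subsets of $\Lambda$, with the Hausdorff metric;
\item[(b)] this map is strictly monotone with respect to inclusion;
\item[(c)] in cases (ii) and (iii), $\omega(z)$ has the same topological type as $\Lambda$, unless $z$ is the other end of $I$.
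\end{itemize}
\end{main}

As pointed out in \cite{Che23}, the trichotomy contains conjectures of Douady, of Douady and Sullivan, and of Herman.

\begin{maincor}\label{C:C}
The map $f$ is linearisable at $0$ if and only if $\alpha$ is a Brjuno number. In that case the Siegel disk is a Jordan domain, and its boundary contains a critical point if and only if $\alpha$ is a Herman number.
\end{maincor}

Theorem~\ref{T:A} was known for $\alpha$ of bounded type, by Zhang \cite{Zha11}, and for quadratic polynomials with almost every $\alpha$, by Petersen and Zakeri \cite{PZ04}. Cheraghi \cite{Che25} proved it for $\alpha$ of high type and maps in the Inou--Shishikura class \cite{IS06}; see also Shishikura and Yang \cite{SY24}. Dudko and Lyubich \cite{DL22} obtained a priori bounds for all neutral quadratic polynomials, and Lim \cite{Lim26} has announced a proof of the quadratic case of the trichotomy based on them. Dudko, Luo and Zhang \cite{DLZ26} extended these bounds to limits of bounded type polynomials with all finite critical points on the boundary of the Siegel disk. Together with \cite{BCR26}, this gave the first sentence of Corollary~\ref{C:C} for polynomials. They state the topological description for general polynomials and rational maps as a conjecture. A bi-critical version of the model appears in \cite{Rus25}.

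We do not use those a priori bounds, and we do not perturb $f$. For each large $n$ we build a maximal disk about $0$ on which the first $2q_{n+1}$ iterates are almost rotations. The changes of coordinates between consecutive disks turn out to have the coarse shape of the model maps in \cite{Che23}. The difficulty is that these disks are not nested, and that other critical orbits may come arbitrarily close to them.

We handle this by measuring distances with chains of disks whose first $q_{n+1}$ iterates are disjoint. The main step, Proposition~\ref{P:enlarge}, is that such a disk can be enlarged by a definite factor at the cost of a few levels. Its proof has two ingredients. An early return of the enlarged disk would force too many crossings in the plane. In the absence of early returns, the Gauss--Bonnet formula leaves no room for an obstacle. The global nature of $f$ enters mainly through the fact that its post-critical set up to time $N$ has $O(N)$ points. Our constants depend on $f$, and our estimates hold only at large levels.

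Several ideas come from earlier work. The disks are relatives of the quasi-invariant curves of P\'erez-Marco \cite{PM97} and the pseudo-Siegel disks of \cite{DL22}; the latter paper also rules out degenerations by spreading them around and using planarity. Our vector field is a truncation of the one introduced by Buff, see \cite{PZ24}. The coarse estimates and their arithmetic use follow the pattern of \cite{Yoc95,Che23,Che25}, and Step 5 of Proposition~\ref{P:change} is analogous to the distortion lemma of \cite{Lim26}. In Proposition~\ref{P:cp} we combine the Schwarzian argument of Graczyk and \'Swi\k{a}tek \cite{GS03} with the use of fjords as holes, as in \cite{Lim26}.

\section{Approximate rotation coordinates}\label{S:charts}
\subsection{Conventions}
The point $0$ has a second preimage, so after a M\"obius conjugation we may assume $f(\infty)=0$. We identify $\C\setminus\{0\}$ with the cylinder $\cyl=\C/\Z$ by $z=e^{2\pi iu}$. Then $0$ and $\infty$ are the \textbf{upper} and \textbf{lower ends}. Distances, disks and derivatives refer to $u$. A map is \textbf{univalent} on a disk if it takes values in $\cyl$ there and has an injective lift to $\C$. We write $\lambda D$ for the concentric dilation of a disk $D$. The letters $c$ and $C$ denote positive constants independent of the level $n$.

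A subset of $\cyl$ is \textbf{small} if its diameter is at most $\eps_0$. Here $\eps_0<1/10$ is fixed so that the image of a small set never contains both ends. The \textbf{hull} $\hat U$ of a small domain $U$ is the union of $U$ and the interiors of the Jordan curves in $U$. It is a small simply connected domain. If $U$ and $f(U)$ are small, then
\begin{equation}\label{E:hull}
f(\hat U)\subset\widehat{f(U)}.
\end{equation}
Indeed, let $W$ be the interior of a Jordan curve $\Gamma\subset U$. Then $\partial f(W)\subset f(\Gamma)$, so $f(W)$ misses the component of $\hat\C\setminus f(\Gamma)$ which contains the ends.

Let $\alpha_0$ be the fractional part of $\alpha$, and $\alpha_{n+1}$ that of $1/\alpha_n$. Put $\beta_n=\alpha_0\cdots\alpha_n$ and $\gamma_n=\alpha_{n+1}=\beta_{n+1}/\beta_n$, and let $\|\cdot\|$ be the distance to $\Z$. Then $q_n\alpha\equiv(-1)^n\beta_n$ modulo $1$, and $\|k\alpha\|\geq\beta_n$ for $0<k<q_{n+1}$. The points $k\alpha$, $0\leq k<q_n+q_{n+1}$, cut $\R/\Z$ into arcs of lengths $\beta_n$ and $\beta_{n+1}$, and the indices of neighbours differ by $q_n$ or $q_{n+1}$. Also $2q_n\leq q_{n+2}\leq 2q_{n+1}/\gamma_n$. Since $\gamma_n\gamma_{n+1}<1/2$ and $\gamma_n+\gamma_{n+1}\leq3/2$,
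\begin{equation}\label{E:two}
(\gamma_n+1/10)(\gamma_{n+1}+1/10)<2/3.
\end{equation}

\subsection{The coordinates $\Psi_n$}
Let $g_n=f^{q_n}-\mathrm{id}$. We always take the representative of $g_n$ modulo $\Z$ which is close to $0$.

\begin{propo}\label{P:chart}
There is a constant $R$ such that for all large $n$ there is a univalent map $\Psi_n:\{\Im w>-20\}\to\C$ with the following properties. We have $\Psi_n(w+1/\beta_n)=\Psi_n(w)+1$, and $\Psi_n(w)-\beta_nw$ tends to a purely imaginary constant as $\Im w\to+\infty$. Moreover, on the set $y=\Im w\geq-10$:
\begin{itemize}
\item[(i)] For $0\leq k\leq2q_{n+1}$ we have $f^k\circ\Psi_n=\Psi_n\circ T_k$, where
\[T_k(w)=w+k\alpha/\beta_n+e_k(w),\qquad |e_k|,\ |e_k'|\leq1/100.\]
For $y\geq1$ we have $e_k=O(y^{-1})$, $e_k'=O(y^{-2})$ and $e_{q_n}=O(y^{-2})$.
\item[(ii)] At $u=\Psi_n(w)$ we have $\Psi_n'(w)=(-1)^ng_n(u)(1-g_n'(u)/2)$. Both $|g_n'(u)|$ and $|\Psi_n''/\Psi_n'|$ are at most $1/100$.
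\item[(iii)] $\sup|\Psi_n'|\to0$ as $n\to\infty$.
\item[(iv)] There is $w_n^*\in\R$ such that some $f^k$, $k\leq2q_{n+1}$, is not univalent on the disk of radius $3R|\Psi_n'(w_n^*)|$ about $\Psi_n(w_n^*)$.
\end{itemize}
\end{propo}

We write $B_n=\Psi_n(\{\Im w\geq0\})$ and call $\Im w$ the \textbf{height}. The coordinate $w$ is read modulo $1/\beta_n$. By (i), each $T_k$ is injective. For $w,w'$ at the same height, some $T_k(w)$ is within distance $2$ of $w'$.

\begin{proof}
In this proof the implied constants are absolute and $R$ is large. Assume $\beta_n<1/(4R)$, drop the index $n$, and put $Q=2q_{n+1}$. Call $u$ \textbf{regular} if $0<|g(u)|\leq1/(4R)$, if $|g'(u)|\leq R^{-1/4}$, and if all $f^k$, $k\leq Q$, are univalent on the disk of radius $R|g(u)|$ about $u$. Let $v=g(1-g'/2)$. By Koebe's theorem, on the disk of radius $100|g(u)|$ about a regular point,
\begin{equation}\label{E:local}
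g'=g'(u)+O(1/R),\quad v'=O(|g'(u)|+1/R),\quad v=g(u)(1+O(R^{-1/4})).
\end{equation}

\step{Step 1. Construction of $\Psi$.}
Points near the upper end are regular. There $v$ is holomorphic in $z$, with value $(-1)^n\beta$ at $z=0$. So the equation $\Psi'=(-1)^nv\circ\Psi$ has a solution for large $\Im w$, with the stated periodicity and asymptotics.

Continue it to larger half-planes for as long as its values are regular. This must stop. Otherwise $\Psi$ is entire with bounded derivative, hence affine, and $f$ has no critical point in $\cyl$. But the ends account for at most $d-1$ of the $2d-2$ critical points. Translate $w$ so that the process stops at $\Im w=0$. By \eqref{E:local}, $\Psi$ extends to $\Im w>-20$, and its values are regular for $\Im w\geq0$.

If $\Psi(w)=\Psi(w')$ in $\cyl$, uniqueness of solutions gives $\Psi(w+it)=\Psi(w'+it)$ for all $t\geq0$. Hence $w-w'\in\Z/\beta$, and $\Psi$ is univalent.

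\step{Step 2. Almost invariance of $v$.}
Let $u$ be regular. Suppose a lift of $h=f^k$ is univalent on the disk of radius $m|g(u)|$ about $u$, where $m\geq R$. Put $\nu=g(u)h''(u)/h'(u)=O(1/m)$. As $h$ commutes with $f^q$,
\begin{align*}
g(h(u))&=h'(u)g(u)\big(1+\nu/2+O(m^{-2})\big),\\
1+g'(h(u))&=(1+g'(u))\big(1+\nu+O(m^{-2})\big).
\end{align*}
The terms linear in $\nu$ cancel in $v$, so
\begin{equation}\label{E:cov}
v(h(u))=h'(u)v(u)\big(1+O(|g'(u)|/m+m^{-2})\big).
\end{equation}

\step{Step 3. Proof of (i).}
For large $\Im w$ the maps $T_k$ are defined, $e_k\to0$ at the upper end, and $T_k'(w)=h'(u)v(u)/v(h(u))$ with $u=\Psi(w)$. Let $y_1\geq0$ be least such that all $e_k$, $k\leq Q$, extend to $\Im w>y_1$ with $|e_k|\leq1$.

On this half-plane \eqref{E:cov} gives $e_k'=O(R^{-5/4})$, so $T_k$ is injective. By Koebe's theorem we may then take $m\geq c(y-y_1)$. By the theorems of Koebe and Cauchy,
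\[g'(u)=\Psi'(T_qw)T_q'(w)/\Psi'(w)-1=O(1/(y-y_1)).\]
Thus $e_k'=O(\min\{R^{-5/4},(y-y_1)^{-2}\})$. Integration from the upper end gives $e_k=O(R^{-5/8})$. Hence $y_1=0$, and $e_k=O(1/y)$. The maps $f^k$ and $\Psi$ are almost affine on the disks in \eqref{E:local}, so the bounds $1/100$ extend to $y\geq-10$.

Finally write $T_q(w)=w+s$. For $y\geq1$, Taylor's formula gives
\[g=s\Psi'\big(1+s\Psi''/(2\Psi')+O(y^{-2})\big),\qquad g'=s\Psi''/\Psi'+O(y^{-2}).\]
Therefore $v=s\Psi'(1+O(y^{-2}))$, that is, $s=(-1)^n+O(y^{-2})$.

\step{Step 4. Proof of (ii).}
By Step 2, $g'(f^k(u))=g'(u)+O(1/R)$. With \eqref{E:local}, this shows that $g'\circ\Psi$ oscillates by $O(1/R)$ on each horizontal line $y\geq0$. Its mean on that line is its value $0$ at the upper end. So $g'=O(1/R)$, and (ii) follows from \eqref{E:local}.

\step{Step 5. Proof of (iii) and (iv).}
Suppose $|g_n(u_n)|\geq c$ for points $u_n\in B_n$ and infinitely many $n$. By (i), the first $q_{n+1}$ iterates of the disk of radius $c/4$ about $u_n$ are disjoint. The points $u_n$ cannot tend to an end, because $f$ is close to a rotation near the upper end and maps the lower end to it. So some disk $D$ has pairwise disjoint iterates, and hence lies in the Fatou set. By \eqref{E:local}, $f^{q_n}$ has a non-constant limit on $D$. By Sullivan's theorem \cite{Sul85} and the classification of periodic components, $D$ is eventually mapped into a rotation domain. There its iterates cannot be disjoint. This proves (iii).

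For large $n$, both inequalities bounding $|g|$ and $|g'|$ in the definition of regularity are therefore strict on $\Psi(\R)$. If (iv) failed, the continuation in Step 1 would not have stopped.
\end{proof}

\section{The changes of coordinates}\label{S:change}
Write $T_{q_{n+1}}(w)=w+\xi_n(w)$, where $\xi_n\to(-1)^{n+1}\gamma_n$ at the upper end, and put
\[m_n(y)=\max_{\Im w=y}|\xi_n(w)|.\]
On $y\geq-10$ the function $\log m_n$ is convex and non-increasing, and $\gamma_n\leq m_n\leq2$.

\subsection{Definite non-linearity}
\begin{propo}\label{P:NL}
There is $c>0$ such that $m_n(1)\geq c$ for all large $n$.
\end{propo}

\begin{proof}
Suppose $m_n(1)\to0$ along a sequence of levels. We take all limits along a non-principal ultrafilter on that sequence. A limiting statement which holds for every sequence of integers $k=k(n)$ then holds uniformly in $k$. By convexity, $\xi_n\to0$ uniformly on $\Im w\geq-5$. Put
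\[q=q_{n+1},\quad G=f^q,\quad u_k=\Psi_n(w_n^*+k\alpha/\beta_n),\quad r_k=|\Psi_n'(w_n^*+k\alpha/\beta_n)|.\]
We call the coordinate $(u-u_k)/r_k$ the \textbf{frame} $k$. The frames $k$ and $k+q$ agree in the limit. Let $\Omega_k$ be the largest domain containing $0$ on which $G$, read in frame $k$, converges locally uniformly to the identity. It contains the unit disk.

\step{Step 1. Each $\Omega_k$ is conformally a disk.}
Let $0\leq j\leq q$. On compact subsets of $\Omega_k$ the map $G$ is injective with values in $\cyl$, hence so is $f^j$. By Koebe's theorem, $f^j$ read from frame $k$ to frame $k+j$ converges to a univalent map on $\Omega_k$. In particular all these images are small. By \eqref{E:hull} and the maximum principle, $\Omega_k$ is simply connected.

As $f^j$ commutes with $G$, its limit maps $\Omega_k$ into $\Omega_{k+j}$. It is an isomorphism, since $f^{q-j}\circ f^j=G$. If $\Omega_0=\C$, all $f^j$ with $j\leq2q$ are univalent on arbitrarily large disks in frame $0$. This contradicts Proposition~\ref{P:chart}(iv).

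\step{Step 2. The group of returns.}
Call a sequence $0<p<q$ a \textbf{return} if $f^p(E)$ meets $E$ for some compact $E\subset\Omega_0$. If $r_p/r_0\to0$, then $G$ is univalent on disks which exhaust the plane in frame $p$. By Koebe's theorem its limit in that frame is affine, so $\Omega_p=\C$, which is impossible. By symmetry, $r_p\asymp r_0$. The frames $0$ and $p$ thus differ by a bounded affine map. Under this map $\Omega_0$ and $\Omega_p$ intersect, so they coincide.

Hence each return converges to an automorphism of $\Omega_0$. Together with the identity, these limits form an abelian group $\Gamma$. The limit of a return moves $0$ by a definite amount, because $\|p\alpha\|\geq\beta_n$. So $\Gamma$ is a discrete abelian Fuchsian group, and its Dirichlet domain at $0$ has infinite hyperbolic area.

Given $A$, choose a compact set $E$ of area $A$ in the interior of this domain. The sets $f^k(E)$, $0\leq k<q$, are pairwise disjoint. Indeed, if $f^i(E)$ meets $f^j(E)$ with $i<j$, then $G(E)$ meets $f^{j-i}(G(E))$. Then $j-i$ is a return whose limit maps a point of $E$ into $E$.

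\step{Step 3. The area estimate.}
Let $X$ be the sphere punctured at the two ends, the critical values of $G$, and the points $u_k$ and $u_k+r_k/2$ for $0\leq k<q$. By the Gauss--Bonnet formula, the hyperbolic area of $X$ is $O(q)$.

We claim that in frame $k$ the hyperbolic density of $X$ at points $x_n\to x\in\Omega_k$ is asymptotically at least that of $\Omega_k$ at $x$. Let $\pi:\mathbb D\to X$ be a universal covering with $\pi(0)=x_n$. Lift it through $G$ to a map $\tilde\pi$ with $\tilde\pi(0)$ close to $x_n$. In frame $k$ both maps omit points near $0$ and $1/2$, so both converge. Their limits agree near $0$, hence everywhere. If the limit is not constant, the relation $G\circ\tilde\pi=\pi$ shows that its image lies in $\Omega_k$. The claim follows from the Schwarz lemma.

Each of the $q$ disjoint sets $f^k(E)$ thus has area at least $A-o(1)$ in $X$. This is a contradiction when $A$ is large.
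\end{proof}

\subsection{Dominant Fourier modes}
Let $y_n^*$ be the least $y\geq0$ with $m_n(y)\leq2\gamma_n$. A height $y\geq1/\eps$ is \textbf{$\eps$-good} if for some integer $k\geq1$ we have $|\xi_n'/\xi_n-2\pi ik|\leq\eps$ on the band $|\Im w-y|\leq1/\eps$.

\begin{lem}\label{L:modes}
For all large $n$ the following hold.
\begin{itemize}
\item[(i)] The slope of $\log m_n$ is bounded on $y\geq-5$. The functions $\xi_n(w+\cdot)/m_n(\Im w)$, $\Im w\geq0$, form a normal family on $4\mathbb D$, and no limit vanishes identically.
\item[(ii)] For small $\eps$, the heights in $[0,y_n^*]$ which are not $\eps$-good are covered by $C(\eps)$ unit intervals.
\item[(iii)] For $0\leq y\leq y+t\leq y_n^*$ we have $m_n(y+t)\leq Ce^{-t}m_n(y)$. Moreover,
\[c\log(1/\gamma_n)-C\leq y_n^*\leq C\log(1/\gamma_n)+C.\]
\end{itemize}
\end{lem}

\begin{proof}
The slope bound follows from convexity and Proposition~\ref{P:NL}. As $T_k$ commutes with $T_{q_{n+1}}$,
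\begin{equation}\label{E:xi}
\xi_n(T_kw)=\xi_n(w)(1+\delta),\qquad|\delta|\leq\min\{1/100,Cy^{-2}\}.
\end{equation}
So $|\xi_n|\geq m_n(\Im w)/2$ somewhere within distance $2$ of any $w$. This proves (i).

Suppose $y\to\infty$ and the slope of $\log m_n$ varies by $o(1)$ on longer and longer intervals about $y$. By \eqref{E:xi} with $k=q_n$, any limit of the functions in (i) is entire and $1$-periodic. It is bounded by $e^{-\kappa\Im w}$ for some $\kappa\geq0$, so it has the form $Ae^{2\pi ikw}$ with $k\geq0$. The slope is monotone and bounded. Hence (ii) holds if we allow $k=0$ in the definition of a good height.

If $k=0$ occurs at height $y$, then \eqref{E:xi} shows that $\xi_n$ varies by a factor $1+O(\eps)$ on the line $\Im w=y$. Its mean on this line is $\pm\gamma_n$. So $m_n(y)<2\gamma_n$, and $y>y_n^*$. This proves (ii).

At a good height the slope of $\log m_n$ is less than $-1$, and by convexity the same holds at all lower heights. This gives the first part of (iii). The second follows from $m_n(0)\asymp1$ and $m_n(y_n^*)\asymp\gamma_n$.
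\end{proof}

\subsection{The shape of the changes of coordinates}
Put $L_n(t)=\log\min\{1+t,1/\gamma_n\}$.

\begin{propo}\label{P:change}
There is $\eta_0\geq1$ such that for large $n$ the map $\varphi_n=\Psi_n^{-1}\circ\Psi_{n+1}$ sends $\{\Im\zeta\geq\eta_0-1\}$ into $\{\Im w>0\}$. Let $\tau_n(\theta)=\Im\varphi_n(\theta/\beta_{n+1}+i\eta_0)$ for $\theta\in\R/\Z$. There is a non-decreasing, $\frac1{10}$-Lipschitz function $Z_n:[0,\infty)\to[0,y_n^*]$ such that, with
\[\Phi_n(\theta,t)=\gamma_nt+\max\{\tau_n(\theta),Z_n(t)\},\]
the following hold.
\begin{itemize}
\item[(i)] For $t\geq0$, $\varphi_n(\theta/\beta_{n+1}+i(t+\eta_0))=\theta/\beta_n+i\Phi_n(\theta,t)+O(1)$.
\item[(ii)] $Z_n(0)\leq C$, and for $t\leq u$,
\[c(L_n(u)-L_n(t))-C\leq Z_n(u)-Z_n(t)\leq C(L_n(u)-L_n(t))+C.\]
\item[(iii)] $\max\tau_n=y_n^*+O(1)$. If $\|\theta'-\theta-k\alpha\|\leq4\beta_{n+1}$ with $|k|\leq2q_{n+1}$, then $\tau_n(\theta')=\tau_n(\theta)+O(1)$.
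\end{itemize}
\end{propo}

\begin{proof}
We drop the index from $\xi$, $m$, $\gamma$, $y^*$ and $\varphi$. We have $g_{n+1}(\Psi_n(w))=\Psi_n(w+\xi)-\Psi_n(w)$. By Proposition~\ref{P:chart}(ii), whenever $\Psi_{n+1}(\zeta)=\Psi_n(w)$ with $\eta=\Im\zeta\geq0$ and $\Im w\geq-1$,
\begin{equation}\label{E:ode}
\Psi_{n+1}'(\zeta)/\Psi_n'(w)=(-1)^{n+1}\xi(w)(1+\delta),\qquad|\delta|\leq\min\{1/20,Cm(\Im w)\}.
\end{equation}

\step{Step 1. If $0\leq\Im w\leq y^*+1$, then $\eta|\xi(w)|\leq C$.}
Suppose $\eta|\xi(w)|\to\infty$ along a sequence. By Koebe's theorem, $B_{n+1}$ contains a disk about $\Psi_n(w)$ whose radius is $\gg|\Psi_n'(w)|$, and on which $|g_{n+1}|$ is constant up to a factor $2$.

If $y^*\to\infty$, there is a good height within bounded distance of $\Im w$. There $|g_{n+1}\circ\Psi_n|$ changes by a factor larger than $100$ over a unit vertical step, a contradiction.

If $y^*$ stays bounded, apply some $f^k$, $k\leq2q_{n+1}$, to bring $\Re w$ within $2$ of $w_n^*$. This changes $\eta$ by at most $1$, and $|\xi|$ by a bounded factor. Now $B_{n+1}$ contains the disk in Proposition~\ref{P:chart}(iv). But every $f^j$ with $j\leq2q_{n+2}$ has an injective lift on $B_{n+1}$, again a contradiction.

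\step{Step 2. Existence of $\eta_0$.}
Fix $x\in\R$. Follow $w(\eta)=\varphi(x+i\eta)$ as $\eta$ decreases from $+\infty$, for as long as $\eta\geq0$ and $y(\eta)=\Im w(\eta)\geq0$. By \eqref{E:ode}, $w'=\pm i\xi(w)(1+\delta)$. For larger values of $\eta$ the curve leaves the unit disk about $w(\eta)$. By Lemma~\ref{L:modes}(i), it passes on the way through a point where $|\xi|\geq cm(y(\eta))$. Applying Step 1 at that point,
\begin{equation}\label{E:time}
\eta\leq C/m(y(\eta))\quad\text{whenever }y(\eta)\leq y^*.
\end{equation}
In particular $y(\eta)=0$ forces $\eta\leq C$. This gives $\eta_0$.

\step{Step 3. We have $\tau_n\leq y^*+C$.}
Write $k\leq2q_{n+2}$ as $lq_{n+1}+j$, with $j<q_{n+1}$ and $l\leq4/\gamma$. Above height $y^*$ we have $|\xi|\leq2\gamma$. So on $\{\Im w>y^*+9\}$ the map $f^k$ is represented by $T_j\circ T_{q_{n+1}}^l$, which is injective and changes heights by at most $9$.

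Some such $f^k$ takes $\Psi_{n+1}(\theta/\beta_{n+1}+i\eta_0)$ to within $O(|\Psi_{n+1}'|)=O(|\Psi_n'|)$ of $\Psi_{n+1}(w_{n+1}^*)$. If $\tau_n(\theta)-y^*$ were large, the disk of Proposition~\ref{P:chart}(iv) at level $n+1$ would lie in $\Psi_n(\{\Im w>y^*+9\})$. This is impossible.

\step{Step 4. The range $\eta_0\leq\eta\leq C_1/\gamma$, for any fixed $C_1\geq\eta_0$.}
Let $Y(\eta)$ be the least $y\in[0,y^*]$ with $m(y)\leq1/\eta$, or $y^*$ if there is none. Put $\tau=y(\eta_0)$. We claim that
\begin{equation}\label{E:height}
y(\eta)=\max\{\tau,Y(\eta)\}+O(1).
\end{equation}
Above height $Y(\eta)$ the speed of the curve is $O(1/\eta)$, which gives the upper bound. By \eqref{E:time} and Lemma~\ref{L:modes}(iii), $y(\eta)\geq Y(\eta)-C$. Let $\tau'=\min\{\tau,y^*\}$, so that $\tau'\geq\tau-C$. If $y(\eta)\leq\tau'-1$, the curve has crossed the band between heights $\tau'-1$ and $\tau'$. This takes time at least $c/m(\tau')$, so $Y(\eta)\geq\tau'-C$. This proves \eqref{E:height}.

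Next we show that $\Re w(\eta)$ varies by $O(1)$. The curve stays below height $y^*+C$. All its visits to a unit band at height $y$ occur at times $\eta\leq C/m(y)$ and at speed $O(m(y))$. So its total length in each unit band is bounded. Fix a small $\eps$. By Lemma~\ref{L:modes}(ii), the curve consists of arcs of bounded total length, together with boundedly many arcs each lying over one interval of $\eps$-good heights.

Over such an interval, $\partial_x\arg\xi=2\pi k+O(\eps)$ and $\partial_y\arg\xi=O(\eps)$. By the Cauchy--Riemann equations, \eqref{E:xi} and the bound on $e_{q_n}$,
\[\frac{d}{dy}\int_{x_0}^{x_0+1}\arg\xi(x+iy)\,dx=\log\Big|\frac{\xi(x_0+1+iy)}{\xi(x_0+iy)}\Big|=O(y^{-2}).\]
So $\arg\xi$ has bounded oscillation on vertical lines, and it suffices to bound its oscillation along the arc. Along the arc, $\arg\xi$ is strictly increasing whenever $\pm i\xi$ is real and positive. It is strictly decreasing whenever $\pm i\xi$ is real and negative. It cannot cross these values in the opposite direction, so its oscillation is at most $4\pi$.

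\step{Step 5. The range $t=\gamma\eta\geq C_1$, with $C_1$ large.}
As $\Im\varphi$ is positive and harmonic, with asymptotic slope $\gamma$, we have $\Im\varphi\geq t-\eta_0$. For $k\leq2q_{n+1}$ the map $\varphi$ conjugates the maps $T_k$ of levels $n+1$ and $n$. Hence $\varphi'(T_k\zeta)=\varphi'(\zeta)(1+O(t^{-2}))$. The points $T_k\zeta$ are $O(1/\gamma)$-dense in the horizontal line through $\zeta$, and the mean of $\log\varphi'$ on this line is $\log\gamma$.

Koebe's theorem gives $(\log\varphi')'=O(\gamma/t)$, and therefore $\log(\varphi'/\gamma)=O(1/t)$. Cauchy's estimate improves the first bound to $O(\gamma/t^2)$, and hence the second to $O(t^{-2})$. Integrating,
\[\varphi(\zeta)=\gamma\zeta+i\lambda+O(1),\]
where $i\lambda$ is the limit of $\varphi(\zeta)-\gamma\zeta$ at the upper end. The number $\lambda$ is real by the normalisation of $\Psi_n$ and $\Psi_{n+1}$. Comparison with \eqref{E:height} at $\eta=C_1/\gamma$ gives $\lambda=y^*+O(1)$.

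\step{Step 6. Conclusion.}
By Lemma~\ref{L:modes}, the function $t\mapsto Y(t+\eta_0)$ satisfies (ii). It therefore differs by $O(1)$ from
\[Z_n(t)=\inf_{t'\geq0}\big(Y(t'+\eta_0)+|t-t'|/10\big).\]
Steps 3--5 now give (i). The mean of $\tau_n$ is $\gamma\eta_0+\lambda$, so $\max\tau_n=y^*+O(1)$ by Step 3. The rest of (iii) follows from the conjugacy in Step 5 and the bound $|\varphi'|\leq C$.
\end{proof}

\section{Uniform contraction}\label{S:cells}
\subsection{Cells and chains}
A disk $D$ is an \textbf{$n$-cell} if the sets $f^k(2D)$, $0\leq k<q_{n+1}$, are small and have pairwise disjoint hulls. Every $(n+1)$-cell is an $n$-cell. A \textbf{chain} is a finite sequence of cells in which consecutive members intersect. We let $\dist_n(x,x')$ be the least number of members in a chain of $n$-cells joining $x$ to $x'$.

We use the following classical fact \cite[Theorem 2.3]{Hay94}. For each $\nu$, the holomorphic functions $h$ on $2\mathbb D$ which take each value at most $\nu$ times, normalised by $h(0)=0$ and $\diam h(\mathbb D)=1$, form a compact family.

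\begin{lem}\label{L:valence}
If $D$ is an $n$-cell and $k<q_{n+1}$, then $f^k$ is at most $d^{2d-2}$-to-one on $2D$. Consequently $f^k(2D)$ contains the $c\diam f^k(D)$-neighbourhood of $f^k(D)$.
\end{lem}

\begin{proof}
Let $U_j$ be the hull of $f^j(2D)$. By \eqref{E:hull}, $f(U_j)\subset U_{j+1}$. As $U_{j+1}$ is simply connected, $f$ is injective on $U_j$ unless $U_{j+1}$ contains a critical value. This happens for at most $2d-2$ values of $j$.
\end{proof}

Call a level $n$ \textbf{wide} if $q_{n+1}\geq\frac32q_n$. Of any two consecutive levels, at least one is wide.

\begin{lem}\label{L:chains}
Let $n$ be large, and let $\Im w\geq0$ and $\Im w'\geq0$.
\begin{itemize}
\item[(i)] The disk of radius $|\Psi_n'(w)|/10$ about $\Psi_n(w)$ is an $n$-cell. Hence $\dist_n(\Psi_n(w),\Psi_n(w'))\leq C(1+|w-w'|)$, and every point of $B_{n+1}$ is within $\dist_n$-distance $C$ of $B_n$.
\item[(ii)] If $\Im w\geq5L$, a chain of $L$ $n$-cells containing $\Psi_n(w)$ lies in the $\Psi_n$-image of the disk of radius $5L$ about $w$.
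\item[(iii)] Suppose $k=0$, or $n$ is wide and $k\leq q_{n+1}/4$. The image under $f^k$ of a chain of $L$ $n$-cells containing $\Psi_n(w)$ has diameter at most $C^L|\Psi_n'(T_kw)|$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from Propositions~\ref{P:chart} and~\ref{P:change}. The double of an $n$-cell cannot contain both $x$ and $f^{q_n}(x)$. So a cell containing $x$ has radius at most $|g_n(x)|$, which gives (ii).

For (iii), let $x=f^k(\Psi_n(w))$ and $x'=f^{q_n}(x)$. Let $d_i$ be the diameter of the image of the $i$-th cell, counted from one containing $\Psi_n(w)$. As $k+q_n<q_{n+1}$, the image of the doubled cell cannot contain both $x$ and $x'$. By Lemma~\ref{L:valence}, $cd_i\leq d_1+\dots+d_{i-1}+|x-x'|$.
\end{proof}

\subsection{Counting crossings}
Fix a wide level $\ell$ and put $N=\lfloor q_{\ell+1}/4\rfloor$. A domain $Y$ is a \textbf{piece}, with constants $c$ and $J$, if there is a domain $Y'\supset Y$ such that for all $0\leq k\leq N$:
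\begin{itemize}
\item[(P1)] $f^k(Y')$ is small and contains the $c\diam f^k(Y)$-neighbourhood of $f^k(Y)$;
\item[(P2)] $f^{k+p}(Y')$ meets $f^k(Y')$ for at most $J$ values of $p$ in the set
\[\{1,\dots,N\}\cup\{q_\ell,2q_\ell,\dots,(J+1)q_\ell\}.\]
\end{itemize}
An $\ell$-cell is a piece with $Y'=2Y$ and $J=0$. A \textbf{ray} is a set $\Psi_\ell(w+i[0,\infty))$, and we say that it starts at height $\Im w$.

\begin{lem}\label{L:cross}
Let $\Sigma$ be a union of $L$ pieces, each with $J\leq J_0$, and at most two rays starting at height at least $J_0$. For each piece $Y$ of $\Sigma$ and each $k\leq N$, the set $f^k(Y)$ meets $O(L)$ of the sets $f^{k'}(\Sigma)$, $k'\leq N$. There are $O(L^2N)$ pairs $k,k'\leq N$ such that $f^k(\Sigma)$ meets $f^{k'}(\Sigma)$. The implied constants depend only on $c$ and $J_0$.
\end{lem}

\begin{proof}
Let $r=\diam f^k(Y)$. First let $Y_1$ be a piece, and consider those $k'$ for which $f^{k'}(Y_1)$ meets $f^k(Y)$.

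If $\diam f^{k'}(Y_1)<cr$, then $f^{k'}(Y_1)\subset f^k(Y')$. The differences between such values of $k'$ are return times as in (P2), so there are at most $J_0+1$ such values. For each remaining $k'$, the set $f^{k'}(Y_1')$ contains a disk of radius $c^2r$ centred in $f^k(Y)$. By (P2) for $Y_1$, no point lies in more than $J_0+1$ of these disks. So their number is bounded.

Now suppose the $k'$-th image of a ray meets $f^k(Y)$ at $x=\Psi_\ell(w)$. If $|\Psi_\ell'(w)|$ were much smaller than $r$, all the points $f^{jq_\ell}(x)$, $j\leq J+1$, would lie in $f^k(Y')$. This is contrary to (P2). So the $\Psi_\ell$-image of the disk of radius $1/4$ about $w$ contains a disk of radius $\asymp r$ about $x$.

In the coordinate $\Psi_\ell$, the images of the ray lie within $1/100$ of vertical lines spaced at least $1$ apart. Hence these disks are disjoint for different $k'$, and their number is bounded. For the same reason, each image of a ray meets only boundedly many images of the rays. Both assertions follow.
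\end{proof}

Compactify $\cyl$ to a closed disk by adding a circle $\R/\Z$ at the upper end and a point at the lower end. The $k$-th image of the ray from $w$ lands on this circle at $\beta_\ell\Re w+k\alpha$. Two paths whose pairs of landing points are linked must intersect. The pairs $\{\theta,\theta'\}$ and $\{\theta+t,\theta'+t\}$ are linked whenever $0<t<\|\theta-\theta'\|$.

\begin{cor}\label{C:angle}
Fix $L$. If $\Im w,\Im w'\geq0$ and $\dist_\ell(\Psi_\ell(w),\Psi_\ell(w'))\leq L$, then $\|\beta_\ell\Re(w-w')\|\to0$ as $\ell\to\infty$ through wide levels.
\end{cor}

\begin{proof}
Let $\Sigma$ consist of the chain and the rays from $w$ and $w'$. If $\|\beta_\ell\Re(w-w')\|\geq\eps$, then $f^k(\Sigma)$ meets $f^{k'}(\Sigma)$ whenever $(k'-k)\alpha\in(0,\eps)$ modulo $1$. For large $N$ there are at least $c\eps N^2$ such pairs, contrary to Lemma~\ref{L:cross}.
\end{proof}

\subsection{Enlarging cells}
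\begin{propo}\label{P:enlarge}
For every sufficiently large $M$, with $s=\lfloor\sqrt M\rfloor$, the following holds for all sufficiently large $n$. If $D$ is an $(n+s)$-cell containing a point $x$ with $\dist_{n+s}(x,B_{n+s})\leq M$, then $16D$ is an $n$-cell.
\end{propo}

\begin{proof}
Otherwise there are counterexamples with $M\to\infty$, in which $n$ is as large as we please. Put $m=n+s$, $N_3=q_{m-5}$ and $r_k=\diam f^k(D)$. Apply Lemma~\ref{L:chains}(i) and (iii) at a wide level among $m-2$ and $m-1$. By Proposition~\ref{P:chart}(iii), we may assume that $\max_{k\leq N_3}r_k\to0$.

\step{Step 1. A range of times in which the hyperbolic metric is stationary.}
By Lemma~\ref{L:valence} and the compactness of functions of bounded valence, $f^{N_3}$ is univalent on a disk $D'\subset D$ of radius $\asymp r_0$. Moreover $|(f^k)'|\asymp r_k/r_0$ on $\frac12D'$ for all $k\leq N_3$. Fix $a,b\in\frac12D'$ with $|a-b|\asymp r_0$.

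Let $\cP_j$ consist of $a$, $b$, the two ends, the critical values of $f$, and their first $j$ images. It has $O(j)$ points. The sets $S_j=f^{-j}(\cP_{2j})$ increase with $j$.

For $N_3\leq k\leq2N_3$ we have $f^k(S_{N_3})\subset\cP_{3N_3}$, and the sets $f^k(2D)$ are disjoint. One of them therefore contains only $O(1)$ points of $\cP_{3N_3}$. By Lemma~\ref{L:valence}, $S_{N_3}\cap2D$ has $O(1)$ points. Choose $z\in\frac12D'$ at distance at least $cr_0$ from $S_{N_3}$.

Let $\rho_j$ be the hyperbolic density of $\hat\C\setminus S_j$. Then $\rho_j(z)$ increases with $j$, and $\rho_j(z)\asymp1/r_0$ for $j\leq N_3$. By the pigeonhole principle there are levels $n<n_1<n_2\leq m-5$, with $n_2-n_1\geq M^{1/4}/2$, such that
\[\rho_{N_2}(z)/\rho_{N_0}(z)\to1,\qquad\text{where }N_0=q_{n_1},\ N_2=q_{n_2}.\]
Pass to the coordinate $(u-z)/r_0$ and to a subsequence. The complements of $S_{N_0}$ and $S_{N_2}$ converge to their Carath\'eodory kernels at $0$, and the hyperbolic densities converge as well \cite{Hej74}. The two kernels are nested and have the same density at $0$. So they are the same domain $\Omega\subset\C$.

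\step{Step 2. Subdomains of $\Omega$ are pieces.}
Fix domains $0\in E\Subset E'\Subset\Omega$, and put $E_k=f^k(E)$ and $E_k'=f^k(E')$. In Steps 2 and 3 the constants may depend on $E$ and $E'$.

For $k\leq N_2$, the map $f^k$ omits $\cP_{N_2}$ on compact subsets of $\Omega$. This set contains $f^k(a)$ and $f^k(b)$. By Montel's theorem, the maps $(f^k-f^k(z))/r_k$ form a normal family on $\Omega$ without constant limits. Thus $\diam E_k'\asymp r_k$, and (P1) holds. Also, every point of $E_k'$ is at distance $\asymp r_k$ from $\cP_{N_2}$.

Hence if $E_k'$ meets $E_{k'}'$, then $r_k\asymp r_{k'}$. The disjoint sets $f^{k'}(2D)$ contain disks of radius $cr_{k'}$ about $f^{k'}(z)$. So each $E_k'$ meets at most $J$ of the sets $E_{k'}'$, $k'\leq N_2$, with $J$ bounded.

Choose a wide level $\ell$ within $1$ of $(n_1+n_2)/2$, and put $N_1=\lfloor q_{\ell+1}/4\rfloor$. Then
\[N_2/q_{\ell+1}\to\infty,\qquad N_1/(M^2q_{n_1+1})\to\infty.\]
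In particular $E$ is a piece at level $\ell$. By Lemma~\ref{L:chains}(i), a chain of $O(M)$ $\ell$-cells starts with $D$, passes through $B_m,B_{m-1},\dots$, and reaches a point of $B_\ell$ at height at least $J$. Let $\Sigma$ be the union of $E$, this chain, and the ray from that point. It is path connected.

\step{Step 3. For $k\leq2N_0$ and $0<p<N_0$, the hulls of $E_k$ and $E_{k+p}$ are disjoint.}
Suppose first that $E_k$ meets $E_{k+p}$. Then for every $j\geq k$ the set $f^j(\Sigma)\cup f^{j+p}(\Sigma)$ is path connected. It lands at $\theta+j\alpha$ and $\theta+(j+p)\alpha$, for some fixed $\theta$. The sets for $j$ and $j'$ intersect whenever $(j'-j)\alpha\in(0,\|p\alpha\|)$ modulo $1$.

Since $\|p\alpha\|>\beta_{n_1}$, every block of $2q_{n_1+1}$ consecutive integers contains such a $j'$. So at least $cN_1^2/q_{n_1+1}$ pairs of the sets $f^j(\Sigma)$, $j\leq N_1$, intersect. Lemma~\ref{L:cross} allows only $O(M^2N_1)$ pairs, a contradiction.

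If $E_k$ and $E_{k+p}$ are disjoint but their hulls are not, then one of them lies in the hull of the other. By \eqref{E:hull}, the hulls of $E_k,E_{k+p},E_{k+2p},\dots$ are then nested, up to time $N_1$. Let $E_j$ have the largest of these hulls. Each set $f^{k+lp}(\Sigma)$ joins a point of this hull to the upper end, so it meets $E_j$. There are at least $N_1/(2N_0)\gg M$ such sets. This again contradicts Lemma~\ref{L:cross}.

\step{Step 4. The domain $\Omega$ has finite hyperbolic area.}
The surface $X=\hat\C\setminus\cP_{4N_0}$ has area $O(N_0)$. Let $N_0\leq k<2N_0$. The map $f^k$ is a covering over $X$, and $S_{N_0}\subset f^{-k}(\cP_{4N_0})$. So the pull-back of the metric of $X$ by $f^k$ is at least $\rho_{N_0}$.

By Step 3 and the proof of Lemma~\ref{L:valence}, $f^k$ is at most $d^{6d}$-to-one on $E$. Hence the area of $E_k$ in $X$ is at least $d^{-6d}(1-o(1))$ times the area of $E$ in $\Omega$. These $N_0$ sets are disjoint. So the area of $E$ in $\Omega$ is bounded independently of $E$.

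\step{Step 5. Conclusion.}
A plane domain of finite hyperbolic area has finite complement. So we may choose $E$ to contain a circle of radius more than $20$ about $0$. Then $32D\subset\hat E$. By \eqref{E:hull} and Step 3, the sets $f^k(32D)$, $k<N_0$, are small and have disjoint hulls. As $N_0\geq q_{n+1}$, the disk $16D$ is an $n$-cell, a contradiction.
\end{proof}

\section{The straight model}\label{S:model}
An \textbf{orbit over $\theta$} is a finite or infinite sequence of non-negative numbers with $t_n=\Phi_n(\theta,t_{n+1})$. To it we associate the points
\[z_n=\Psi_n\big(\theta/\beta_n+i(t_n+\eta_0)\big).\]
By Proposition~\ref{P:change}(i) and Lemma~\ref{L:chains}(i), there is a constant $C_0$ with $\dist_n(z_n,z_{n+1})\leq C_0$. Fix $M$ as in Proposition~\ref{P:enlarge}, so large that $C_0s+M/4+1\leq M$. Then fix $n_0$ so that all preceding statements hold for $n\geq n_0$. From now on all orbits begin at level $n_0$.

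Each $\Phi_n(\theta,\cdot)$ is strictly increasing, unbounded and $(\gamma_n+1/10)$-Lipschitz. By \eqref{E:two}, long compositions of these maps contract exponentially. This has the following standard consequences, which we call \textbf{stability}.
\begin{itemize}
\item Two infinite orbits over $\theta$ at bounded distance from each other coincide.
\item If $|t_j-\Phi_j(\theta,t_{j+1})|\leq C$ for all $j\geq n$, there is an orbit $(t_j')$ over $\theta$ with $|t_j-t_j'|\leq C'$ for $j\geq n$.
\item Let $(t_j')$ be an orbit over $\theta$. If $t_m\leq t_m'+C$, and $t_j\leq\Phi_j(\theta,t_{j+1})+C$ for $j<m$, then $t_j\leq t_j'+C'$ for $j\leq m$. The same holds for lower bounds.
\end{itemize}

Let $(b_n^m(\theta))_{n\leq m}$ be the orbit with $b_m^m=0$. The continuous functions $b_{n_0}^m$ increase to a lower semi-continuous function $b:\R/\Z\to[0,+\infty]$. A number $t$ is the first term of an infinite orbit over $\theta$ exactly when $(\theta,t)$ belongs to
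\[\cM=\{(\theta,t)\in\R/\Z\times\R\mid t\geq b(\theta)\}.\]
That orbit is unique, and $t_n$ and $z_n$ are continuous functions on $\cM$.

\begin{propo}\label{P:model}
The maps $z_n$ converge uniformly to a map $\chi:\cM\to\cyl$ with the following properties.
\begin{itemize}
\item[(i)] $\dist_n(z_n,\chi)\leq M+1$ for all $n\geq n_0$.
\item[(ii)] $\chi$ is continuous and injective. As $t\to\infty$, we have $\Im\chi\to+\infty$ and $\Re\chi-\theta\to0$, uniformly in $\theta$.
\item[(iii)] The set $H$ formed by $\chi(\cM)$ and the upper end is compact, and contains all limit points of the sets $B_n$.
\item[(iv)] $f:H\to H$ is a homeomorphism. In the coordinate $\chi$ it has the form $(\theta,t)\mapsto(\theta+\alpha,t')$, and $|t_n\circ f^k-t_n|\leq C$ for $|k|\leq2q_{n+1}$.
\item[(v)] $f^{q_n}-\mathrm{id}\to0$ uniformly on $\chi(\cM)$.
\end{itemize}
\end{propo}

\begin{proof}
We first show that for every orbit
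\begin{equation}\label{E:M}
\dist_n(z_n,z_m)\leq M\qquad(m\geq n\geq n_0).
\end{equation}
This is clear if $m-n\leq s$. Otherwise, by downward induction on $n$, a chain of at most $M$ $(n+s)$-cells joins $z_{n+s}$ to $z_m$. Divide it into blocks of at most four consecutive cells. Each block lies in $16D$, where $D$ is its largest member, and $16D$ is an $n$-cell by Proposition~\ref{P:enlarge}. So $\dist_n(z_n,z_m)\leq C_0s+M/4+1\leq M$.

By Lemma~\ref{L:chains}(iii), $|z_m-z_n|\leq C^M|\Psi_n'|$, where the derivative is taken at the preimage of $z_n$. Hence the convergence is uniform, and $\chi$ is continuous.

Let $D$ be the $m$-cell about $z_m$ given by Lemma~\ref{L:chains}(i). There is $j$, independent of $m$, such that $16^jD$ contains $\chi$. By \eqref{E:M} and Proposition~\ref{P:enlarge}, $16^jD$ is an $(m-js)$-cell. Taking $m$ large gives (i).

Suppose $\chi(\theta,t)=\chi(\theta',t')$. Then $\dist_n(z_n,z_n')\leq2M+2$ for all $n$. By Corollary~\ref{C:angle}, $\theta=\theta'$. By Lemma~\ref{L:chains}(ii), $t_n-t_n'$ is bounded, so $t=t'$. For each fixed $n$ we have $t_n\to\infty$ uniformly as $t\to\infty$. So the rest of (ii) follows from the asymptotics of $\Psi_n$ and uniform convergence.

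Each point of $B_m$ is within $o(1)$ of the point $z_m$ of some finite orbit. Along a subsequence, these orbits converge to an infinite orbit or their first terms tend to $\infty$. By \eqref{E:M}, this proves (iii).

Let $|k|\leq2q_{n+1}$. By Proposition~\ref{P:change}(iii), the sequence $(t_j)_{j\geq n}$ satisfies the recursion over $\theta+k\alpha$ up to bounded errors. So it stays within bounded distance of an orbit $(t_j')$ over $\theta+k\alpha$. For $k\geq0$, Proposition~\ref{P:chart} gives $|f^k(z_j)-z_j'|\to0$. Thus $f^k(\chi(\theta,t))=\chi(\theta+k\alpha,t')$. The same construction with $k<0$ gives the inverse. This proves (iv). Taking $k=q_n$, the $\dist_n$-distance between $\chi$ and $f^{q_n}\circ\chi$ is bounded. With Lemma~\ref{L:chains}(iii), this gives (v).
\end{proof}

From now on we identify $\cM$ with $\chi(\cM)$. Note that $f$ maps the half-line of $\cM$ over $\theta$ onto the one over $\theta+\alpha$ by an increasing map.

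\section{The Brjuno and Herman conditions in the tower}\label{S:arith}
\subsection{The arithmetic classes}
Put $\cB_n=\sum_{j\geq n}(\beta_j/\beta_n)\log(1/\gamma_j)$. The number $\alpha$ is a \textbf{Brjuno number} if these sums are finite. For $r\in(0,1)$ let
\[h_r(y)=\begin{cases}e^y&\text{if }y\leq\log(1/r),\\ r^{-1}(y-\log(1/r)+1)&\text{if }y\geq\log(1/r).\end{cases}\]
The number $\alpha$ is a \textbf{Herman number} if for every large $n$ there is $m\geq n$ with $h_{\gamma_{m-1}}\circ\dots\circ h_{\gamma_n}(0)\geq\cB_m$. See \cite{Yoc02} and \cite[Section 6]{Che23}. Numbers of bounded type are Herman numbers.

Define $\hat h_n(t)=h_{\gamma_n}^{-1}(\max\{t,1\})$ for $t\geq0$. Then
\[\hat h_n(t)=\gamma_nt+L_n(t)+O(1),\quad\hat h_n(t)\leq\gamma_nt+\log(1/\gamma_n),\quad\hat h_n(t)\leq\max\{t-1,0\}.\]
For a Brjuno number $\alpha$, the numbers $\sigma_n^m=\hat h_n\circ\dots\circ\hat h_{m-1}(\cB_m)$ decrease to a limit $\sigma_n$ as $m\to\infty$. The Herman condition says that for every large $n$ some $\sigma_n^m$ is zero. By the last inequality above, it holds if and only if the sequence $(\sigma_n)$ is bounded.

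\subsection{A comparison lemma}
Consider sequences of non-decreasing maps $F_n:[0,\infty)\to[0,\infty)$, with orbits defined by $t_n=F_n(t_{n+1})$. For $t\leq u$ write $\Delta F_n=F_n(u)-F_n(t)$ and $\Delta L_n=L_n(u)-L_n(t)$. We distinguish two types:
\begin{align*}
\text{type I:}\quad&F_n(t)\geq\gamma_nt+cL_n(t)-C,&&\Delta F_n\leq\gamma_n(u-t)+C\Delta L_n+C;\\
\text{type II:}\quad&F_n(t)\leq\gamma_nt+CL_n(t)+C,&&\Delta F_n\geq\gamma_n(u-t)+c\Delta L_n-C.
\end{align*}
The sequence $\hat h_n$ is of both types. By Proposition~\ref{P:change}(ii), $\Phi_n(\theta,\cdot)$ is of type I uniformly in $\theta$. It is of type II if $\tau_n(\theta)$ is bounded.

\begin{lem}\label{L:compare}
Let $t_n\leq u_n$ be orbits of a sequence of type I, and $t_n'\leq u_n'$ orbits of a sequence of type II, defined for $n\leq m$.
\begin{itemize}
\item[(i)] If $1+t_m'\leq K(1+t_m)$, then $1+t_n'\leq K'(1+t_n)$ for all $n\leq m$.
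\item[(ii)] If in addition $u_m-t_m\leq K(u_m'-t_m'+1)$, then $u_n-t_n\leq K''(u_n'-t_n'+1)$ for all $n\leq m$.
\end{itemize}
Here $K'$ and $K''$ depend only on $K$, $c$ and $C$.
\end{lem}

\begin{proof}
Fix $K_1\geq\max\{1,K,C/c\}$. Suppose $t_{n+1}'\leq K_1t_{n+1}+E$ with $E\geq0$. Then $L_n(t_{n+1}')\leq L_n(t_{n+1})+\log(K_1+E)$. Hence $t_n'\leq K_1t_n+E'$, where
\begin{equation}\label{E:rec}
E'=\gamma_nE+C\log(K_1+E)+C'.
\end{equation}
Since $E'\leq(\gamma_n+1/10)E+C''$, this recursion stays bounded by \eqref{E:two}. This proves (i).

For (ii), omit the index $n+1$ and suppose $u-t\leq K_1(u'-t')+E$. By (i),
\[\frac{1+u}{1+t}\leq K'(K_1+E)\frac{1+u'}{1+t'}.\]
We have
\[L_n(u)-L_n(t)=\min\Big\{\log\frac{1+u}{1+t},\ \log^+\frac1{\gamma_n(1+t)}\Big\}.\]
Using (i) again, this is at most $L_n(u')-L_n(t')+\log(K'(K_1+E))$. Therefore $u_n-t_n\leq K_1(u_n'-t_n')+E'$, with $E'$ as in \eqref{E:rec} for a larger $C'$. The recursion is again bounded.
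\end{proof}

\subsection{Height functions}
Suppose $\alpha$ is a Brjuno number, and put
\[W_n=C_*\sum_{j\geq n}(\beta_j/\beta_n)\big(1+\log(1/\gamma_j)\big).\]
Choose $C_*\geq5M+5$ so large that $\Phi_n(\theta,W_{n+1})\leq W_n$ for all $\theta$ and $n$. Then $W_n\asymp\cB_n+1$ and $\beta_nW_n\to0$.

Let $(P_n^m(\theta))_{n\leq m}$ be the orbit over $\theta$ with $P_m^m=W_m$. As $m\to\infty$, these decrease to an infinite orbit $(P_n(\theta))$. Put $P=P_{n_0}$, so that $b\leq P$. If $\alpha$ is not a Brjuno number, put $P\equiv+\infty$.

\begin{propo}\label{P:heights}
The following hold.
\begin{itemize}
\item[(i)] If $\alpha$ is a Brjuno number, $P$ is continuous. The set $A=\{t>P(\theta)\}$ satisfies $f(A)=A$, and $t_n\to\infty$ at each of its points.
\item[(ii)] For every $\alpha$, $b=P$ on a dense subset of $\R/\Z$.
\item[(iii)] If $\alpha$ is a Herman number, $b=P$ everywhere.
\item[(iv)] If $\alpha$ is not a Herman number and $(\theta,t)\in\cM$ has $t_n\leq5M+5$ for all $n$, then $t<P(\theta)$.
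\end{itemize}
\end{propo}

\begin{proof}
(i) Let $(\tilde\sigma_n^m)$ be the orbit of $\hat h$ with $\tilde\sigma_m^m=W_m$. As $m\to\infty$, it decreases to an orbit $(\tilde\sigma_n)$. Since $\beta_mW_m\to0$, we have $\tilde\sigma_n\leq\cB_n\leq W_n/2$. By Lemma~\ref{L:compare}(i), $1+\tilde\sigma_n\leq K'(1+P_n(\theta))$ for all $n$ and $\theta$. Also $P_m^m-P_m\leq W_m\leq2(\tilde\sigma_m^m-\tilde\sigma_m)$. By Lemma~\ref{L:compare}(ii),
\[P_n^m(\theta)-P_n(\theta)\leq K''(\tilde\sigma_n^m-\tilde\sigma_n+1).\]
For each $n$, the right-hand side is at most $2K''$ when $m$ is large. By exponential contraction, $P_{n_0}^m\to P$ uniformly. So $P$ is continuous.

A point lies in $A$ exactly when $t_m>W_m$ for some $m$. In that case $t_n-W_n\to\infty$, because $t_n-W_n\leq(\gamma_n+1/10)(t_{n+1}-W_{n+1})$ for $n\geq m$. Thus $A$ is the set where $t_n-W_n\to\infty$. It is invariant by Proposition~\ref{P:model}(iv).

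(ii) By Proposition~\ref{P:change}(iii), we can choose angles $\theta_n$ with $\tau_n(\theta_n)\geq y_n^*-C$ and $\|\theta_n-\theta_{n-1}\|\leq\beta_n$. Their limit $\theta$ satisfies $\|\theta-\theta_n\|\leq4\beta_{n+1}$. Hence
\[\Phi_n(\theta,t)=\gamma_nt+y_n^*+O(1)\quad\text{for all }n\text{ and }t.\]
If $\alpha$ is not a Brjuno number, Lemma~\ref{L:modes}(iii) gives
\[b(\theta)\geq\sum_{j\geq n_0}(\beta_j/\beta_{n_0})(y_j^*-C)=+\infty.\]
Otherwise, $P_n^m(\theta)-b_n^m(\theta)\leq\beta_mW_m/\beta_n+C$. Letting $m\to\infty$, stability gives $b(\theta)=P(\theta)$. In both cases the equality persists along $\theta+\Z\alpha$, since $f$ preserves $\cM$ and $A$.

(iii) Compare the orbits $b^m(\theta)\leq P^m(\theta)$ with the orbits $0\leq\sigma^m$ of $\hat h$. Lemma~\ref{L:compare} gives $P_n^m-b_n^m\leq K''(\sigma_n^m+1)$. For each large $n$ the right-hand side equals $K''$ when $m$ is large. By exponential contraction, $b=P$.

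(iv) We may assume that $\alpha$ is a Brjuno number. As $\tau_n(\theta)\leq t_n$, the sequence $\Phi_n(\theta,\cdot)$ is of type II. Compare the orbits $0\leq\sigma^m$ of $\hat h$, now regarded as type I, with the orbits $t_n\leq P_n^m(\theta)$. Since $W_m-t_m\geq\cB_m$, we obtain $\sigma_n\leq K''(P_n(\theta)-t_n+1)$. The sequence $(\sigma_n)$ is unbounded. So $P_n(\theta)>t_n$ for some $n$, and hence $P(\theta)>t$.
\end{proof}

\section{Topology of the set $\Lambda$}\label{S:top}
\subsection{Cantor bouquets and hairy Jordan curves}
Consider functions $\varrho:\R/\Z\to[0,1]$ which vanish on a dense set, are positive on a dense set, and satisfy
\[\limsup_{\theta'\to\theta^+}\varrho(\theta')=\varrho(\theta)=\limsup_{\theta'\to\theta^-}\varrho(\theta')\quad\text{for all }\theta.\]
As in \cite{Che23}, a \textbf{Cantor bouquet} is the image of a set $\{re^{2\pi i\theta}\mid0\leq r\leq\varrho(\theta)\}$ under a homeomorphism of the sphere. A \textbf{one-sided hairy Jordan curve} is such an image of a set $\{re^{2\pi i\theta}\mid1\leq r\leq1+\varrho(\theta)\}$.

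We use a theorem of Aarts and Oversteegen \cite[Definition 4.7 and Theorem 4.8]{AO93}. An embedding of a set of the second form into the sphere extends to a homeomorphism of the sphere, provided all hairs are sent to the same side of the image of the unit circle.

\subsection{The critical point}
\begin{propo}\label{P:cp}
The set $H$ contains a critical point of $f$. At every critical point in $H$ we have $t_n\leq5M+5$ for all $n$.
\end{propo}

\begin{proof}
The map $f$ is locally injective on $B_n$. So the second statement follows from Proposition~\ref{P:model}(i) and Lemma~\ref{L:chains}(ii).

Suppose that $\alpha$ is of bounded type. By Proposition~\ref{P:heights}, $H$ is a closed Jordan domain. Its interior is invariant and contains the fixed point. So this interior is either the Siegel disk or a relatively compact subdisk of it. In the latter case, Proposition~\ref{P:model}(iii) shows that for large $n$ all iterates of $f$ are univalent on disks of a fixed radius about the points of $B_n$. This contradicts Proposition~\ref{P:chart}(iii)--(iv). Hence $H$ is the closed Siegel disk. By \cite{Zha11}, the boundary of a bounded type Siegel disk of a rational map contains a critical point.

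Now suppose that $\gamma_n\to0$ along a subsequence, so that $y_n^*\to\infty$. Assume that $H$ contains no critical point.

\step{Step 1. Holes in $H$.}
By Proposition~\ref{P:change}(i), $\Im\varphi_n$ drops by at most a constant $C_2$ when $\zeta$ moves vertically upwards in $\{\Im\zeta\geq\eta_0\}$. On the other hand, a vector field $\lambda e^{2\pi ikw}$, with $\lambda\neq0$ and $k\geq1$, has a trajectory running vertically downwards in each vertical strip of width $1$.

Fix $\eps$ small, and then $y_0$ large. By Lemma~\ref{L:modes} there is an $\eps$-good height $y\in[y_0,y_0+C(\eps)]$. The corresponding integer $k$ is bounded. Near this height the error $\delta$ in \eqref{E:ode} is $O(e^{-y_0})$.

By continuous dependence, each horizontal unit segment at height $y$ contains the centre of a disk $V$ with the following property. Every solution of $w'=(-1)^{n+1}i\xi_n(w)(1+\delta)$ which starts in $V$ descends by more than $C_2$. The radius of $V$ can be taken independent of $y_0$ and $n$. Thus $V$ misses $\varphi_n(\{\Im\zeta\geq\eta_0\})$.

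The double of an $(n+1)$-cell cannot contain both $x$ and $f^{q_{n+1}}(x)$. So an $(n+1)$-cell meeting $\Psi_n(V)$ has radius $O(e^{-y_0}|\Psi_n'|)$. For $y_0$ large, Proposition~\ref{P:model}(i) at level $n+1$ shows that $\Psi_n(\frac12V)$ misses $H$.

\step{Step 2. The return map is almost M\"obius.}
The measure $\mu=e^{-2\pi\Im u}\,d\mathrm{Area}$ is finite on a neighbourhood of $H$. Choose a disk $V$ as above over each point $k\alpha/\beta_n$, $0\leq k<q_{n+1}$. These disks have bounded overlap, and the sets $\Psi_n(\frac12V)$ lie in $B_n\setminus H$. By Proposition~\ref{P:model}(iii), their total $\mu$-measure tends to $0$.

Put $u_k=\Psi_n(i+k\alpha/\beta_n)$ and $r_k=|\Psi_n'(i+k\alpha/\beta_n)|$. By bounded distortion,
\[\sum_{0\leq k<q_{n+1}}e^{-2\pi\Im u_k}r_k^2\to0.\]
As $H$ contains no critical point, the Schwarzian derivative of $f$ is $O(e^{-2\pi\Im u})$ on a neighbourhood of $H$. By the chain rule, the Schwarzian derivative of $f^{q_{n+1}}$ is $o(r_0^{-2})$ on the $\Psi_n$-image of the disk of radius $1/2$ about $i$.

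\step{Step 3. The contradiction.}
Pass to limits $\psi$ of $(\Psi_n-u_0)/r_0$ and $\xi$ of $\xi_n$. By Step 2 and analytic continuation, there is a M\"obius map $G$ with $G(\psi(w))=\psi(w+\xi(w))$ on the upper half-plane. By Lemma~\ref{L:modes}, $\xi\not\equiv0$ and $|\xi(w)|\leq Ce^{-\Im w}$.

By Koebe's theorem, $|\psi(iy)|$ and $|\psi'(iy)|^{\pm1}$ grow at most polynomially in $y$. So $G$ is exponentially close to the identity on disks whose inverse radii and distances from $0$ are polynomial in $y$. The numerator of $G(x)-x$ is a polynomial of degree at most two, and it must therefore vanish identically. Thus $\xi\equiv0$, a contradiction.
\end{proof}

Fix a critical point $\cp=(\theta_\cp,t_\cp)$ in $H$. By Propositions~\ref{P:heights} and~\ref{P:cp}, we have $t_\cp\leq P(\theta_\cp)$, with equality exactly when $\alpha$ is a Herman number.

\subsection{Closures of orbits}
Compactify $\cM$ by adding the circle $t=+\infty$. By Proposition~\ref{P:model}(ii), $\chi$ extends to an embedding into the compactified cylinder, and it is the identity on the added circle. Hence $f^{q_n}$ tends uniformly to the identity in the coordinates $(\theta,e^{-t})$. In particular every point of $H$ is recurrent, and $\omega(x)$ is the closure of the orbit of $x$.

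\begin{lem}\label{L:closure}
Let $x\in\cM$ lie on or below the graph of $P$. There is a lower semi-continuous function $b_x$, with $b\leq b_x\leq P$, such that
\[\omega(x)\cap\cM=\{(\theta,t)\mid b_x(\theta)\leq t\leq P(\theta)\}.\]
At every $\theta$, both one-sided lower limits of $b_x$ are equal to $b_x(\theta)$.
\end{lem}

\begin{proof}
By Proposition~\ref{P:heights}(i), $\omega(x)$ lies on or below the graph of $P$. Let $b_x(\theta)$ be the least $t$ with $(\theta,t)\in\omega(x)$, or $+\infty$ if there is none. It is finite when $\alpha$ is a Brjuno number, by compactness.

Suppose $b_x(\theta)<t<P(\theta)$ and $(\theta,t)\notin\omega(x)$. Choose a box $U\times(t',t'')$ about this point which misses $\omega(x)$, with $b_x(\theta)<t'$ and $t''<\inf_UP$. Some point of the orbit of $x$ lies over $U$ and below the box.

Order the points $f^k(x)$, $0\leq k<q_n+q_{n+1}$, by their angles. Neighbours are related by $f^{q_n}$ or $f^{q_{n+1}}$, so for large $n$ they cannot lie on opposite sides of the box. Hence all points of the orbit over $U$ lie below the box. By lower semi-continuity, $b\leq t'$ on $U$. This contradicts Proposition~\ref{P:heights}(ii), and proves the formula.

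If $b_x(\theta)$ is finite, the points $f^{q_n}(\theta,b_x(\theta))$ converge to $(\theta,b_x(\theta))$ from alternating sides. Together with lower semi-continuity, this gives the last statement.
\end{proof}

\subsection{Proof of Theorem~\ref{T:A} and Corollary~\ref{C:C}}
Let $\Lambda=\omega(\cp)$. The point $\cp$ is recurrent and not periodic. If it were in the Fatou set, it would lie in a rotation domain, where $f$ is locally injective. So $\Lambda$ lies in the Julia set.

Suppose $\alpha$ is a Brjuno number. Then $A$ together with the fixed point is an invariant Jordan domain. Its boundary is the graph of $P$, which lies in $\Lambda$ by Lemma~\ref{L:closure}. So this domain is the Siegel disk, and it is a component of $\hat\C\setminus\Lambda$. If $\alpha$ is a Herman number, then $b=P$, and $\Lambda$ is this boundary.

Suppose $\alpha$ is a Brjuno number but not a Herman number. The function $P-b_\cp$ is positive on $\theta_\cp+\mathbb N\alpha$, and it vanishes on the dense set where $b=P$. By Lemma~\ref{L:closure} and the continuity of $P$, a constant multiple of it is an admissible function $\varrho$. All hairs of $\Lambda$ lie outside the Siegel disk. By the theorem of Aarts and Oversteegen, $\Lambda$ is a one-sided hairy Jordan curve.

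Suppose $\alpha$ is not a Brjuno number. Then $\varrho=e^{-b_\cp}$ is admissible for the same reasons, and $\Lambda$ contains the fixed point. Attach a disk to the compactified cylinder along the circle at its upper end. In the resulting sphere, $\chi$ embeds the set $\{b_\cp(\theta)\leq t\leq+\infty\}$ with all hairs outside that disk. Extend this embedding to a homeomorphism of the sphere, and then collapse the disk to a point. This shows that $\Lambda$ is a Cantor bouquet, and completes the proof of Theorem~\ref{T:A}.

In the non-Brjuno case the fixed point lies in the Julia set, so it is not linearisable. In the Brjuno non-Herman case, Propositions~\ref{P:cp} and~\ref{P:heights}(iv) show that no critical point lies on the graph of $P$. Corollary~\ref{C:C} follows. \qed

\section{Dynamics of $f$ on $\Lambda$}
In this section we prove Theorem~\ref{T:B}. Its first sentence follows from Proposition~\ref{P:model}. Let
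\[I=\{(\theta_\cp,t)\mid t_\cp\leq t\leq P(\theta_\cp)\},\]
where $t=+\infty$ stands for the fixed point. By Lemma~\ref{L:closure}, $I\subset\Lambda$. Since $\tau_n(\theta_\cp)$ is bounded,
\begin{equation}\label{E:lowest}
\Phi_n(\theta_\cp,\cdot)\leq\Phi_n(\theta,\cdot)+C\quad\text{for all }\theta\text{ and }n.
\end{equation}

\begin{lem}\label{L:trace}
For $x=(\theta_\cp,t)\in I$ with $t$ finite, $b_x(\theta_\cp)=t$.
\end{lem}

\begin{proof}
Given $k\geq0$, we have $t_m(f^k(x))\geq t_m(x)-C$ for all large $m$, by Proposition~\ref{P:model}(iv). By \eqref{E:lowest} and stability, $t_n(f^k(x))\geq t_n(x)-C'$ for all $n$, with $C'$ independent of $k$. This bound passes to $\omega(x)$. By exponential contraction, no point of $\omega(x)$ over $\theta_\cp$ lies below $x$.
\end{proof}

\begin{lem}\label{L:all}
For every $x\in\Lambda$ there is $x^*\in I$ with $\omega(x)=\omega(x^*)$.
\end{lem}

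\begin{proof}
This is clear for the fixed point, so let $x=(\theta,t)\in\cM$. Choose $0\leq k_m\leq2q_{m+1}$ with $\|\theta+k_m\alpha-\theta_\cp\|\leq\beta_m$. Then $t_m(f^{k_m}(x))\leq t_m(x)+C$. For $n<m$, Proposition~\ref{P:change}(iii) and \eqref{E:lowest} give
\[\Phi_n(\theta+k_m\alpha,\cdot)\leq\Phi_n(\theta,\cdot)+C.\]
By stability, the points $f^{k_m}(x)$ have a limit point $x^*$ over $\theta_\cp$ with $t_n(x^*)\leq t_n(x)+C$ for all $n$. By Lemma~\ref{L:trace} applied to $\cp$, we have $x^*\in I$.

Now choose $0\leq k_m'\leq2q_{m+1}$ with $\|\theta_\cp+k_m'\alpha-\theta\|\leq\beta_m$. The same argument gives a point $x'\in\omega(x^*)$ over $\theta$ with $t_n(x')\leq t_n(x)+C$ for all $n$. So $x'$ is equal to $x$ or lies below it. By Lemma~\ref{L:closure}, $x\in\omega(x^*)$. Since $x^*\in\omega(x)$, the two sets coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
By Lemmas~\ref{L:closure} and~\ref{L:trace}, for $x\in I$ the set $\omega(x)\cap I$ is the subarc of $I$ from $x$ upwards. This proves (b).

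Let $X\subset\Lambda$ be non-empty, closed and invariant. By Lemma~\ref{L:all}, $X$ is the union of the sets $\omega(x)$ with $x\in X\cap I$. So $X=\omega(x)$ for the lowest such point, and $X$ is determined by $X\cap I$.

Let $x_j\to x$ monotonically in $I$. The nested sets $\omega(x_j)$ converge to a closed invariant set. If they decrease, their intersection meets $I$ in the arc from $x$ upwards. If they increase, the closure of their union contains $x$ and lies in $\omega(x)$. In both cases the limit is $\omega(x)$. Thus $\omega$ is a continuous bijection on the compact set $I$, which proves (a).

Finally, the proof of Theorem~\ref{T:A} applies to $\omega(x)$ for every $x\in I$ strictly below the graph of $P$. This gives (c).
\end{proof}

\end{document}
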